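\documentclass[journal]{IEEEtran}
\usepackage{cite}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\DeclareMathOperator{\rank}{rank}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\bY}{\mathbf{Y}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\bJ}{\mathbf{J}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\cF}{\mathcal{F}}

\title{Minimum Uplink for Collision-Free Scheduling in Massive Random Access}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Suppose that $k$ out of $n$ users are active and must be placed in $b\ge k$ slots without collision. A base station that knows the active set can announce a schedule with about $k\log(e)+\log\log(n)$ bits, as Kang and Yu have shown, but learning that set takes about $k\log(n/k)$ bits of uplink. Can an interactive protocol avoid this cost by learning only what scheduling requires? This paper shows that it cannot. Over any additive uplink with $q$ states, and with unlimited feedback, every deterministic zero-error protocol uses at least $\lfloor k/2\rfloor\log(n/b)/(2\log(q))$ uplink slots. The same method shows that deterministic conflict resolution with idle/success/collision feedback takes $\Theta(k+k\log(n/k))$ slots for all $2\le k\le n$. The tree algorithm is therefore optimal in order, which closes the gap left by the $\Omega(k\log(n)/\log(k))$ bound of Greenberg and Winograd from 1985. When served users stay silent, the leading constant is found to within a factor of two. The order is unchanged if only a constant fraction of the users must be served, or if each packet carries a control header of up to $0.49\log(n/k)$ bits. Extensions are given to multiplicity feedback and to several users per slot. On the downlink, the method improves the Fredman--Koml\'os bound by a factor of order $k$ for balanced perfect hash families.
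\end{abstract}

\section{Introduction}\label{sec:intro}

\IEEEPARstart{T}{his} paper concerns the overhead of scheduled random access, in which a base station (BS) serves an unknown set of $k$ active users from a much larger population of $n$. In the scheme studied by Kang and Yu \cite{KY}, the BS first detects the active users, then broadcasts a schedule, and finally receives the payloads. They show that the broadcast need not name the users. By way of perfect hashing, about $\log(e)$ bits per active user suffice, plus a total of $O(\log\log(n))$ bits.

This saving leaves the detection phase, at about $\log(n/k)$ bits per active user, as the dominant overhead. Yet detection appears to do more than is needed. The schedule says little about who is active, so a protocol that alternates uplink slots with feedback might hope to reach a schedule without ever identifying the users. This paper asks: How many uplink slots does a zero-error protocol need in order to produce a collision-free schedule?

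On the collision channel, this is the classic problem of deterministic conflict resolution. The tree algorithm \cite{Cap,TM} serves every user within $O(k+k\log(n/k))$ slots, and Koml\'os and Greenberg \cite{KG} attain the same order non-adaptively. For adaptive protocols, Greenberg and Winograd \cite{GW} proved a lower bound of $\Omega(k\log(n)/\log(k))$. To our knowledge this has remained the best published converse; see \cite{DKS,Survey}. When $n$ is polynomial in $k$, it gives only the trivial $\Omega(k)$. It thus leaves open whether a deterministic protocol can have constant worst-case throughput in exactly the regime of massive connectivity.

The main result of this paper is that scheduling is as costly as detection, up to a constant factor. On the collision channel, a schedule over $b\le n/2$ slots takes $\Theta(k\log(n/b))$ uplink slots, and conflict resolution takes $\Theta(k+k\log(n/k))$ slots. The converse holds for every finite additive uplink and places no limit on the feedback. It is also tight for receivers that count the transmissions in a slot up to any threshold.

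The proof is short. We run the protocol on an input that cannot occur, in which some users are present twice. Two copies of a user can never be separated, so a correct protocol must in effect test whether two sets are disjoint. The known rank of the disjointness matrix then bounds the number of slots. The same rank bound also gives a new converse for a natural class of the feedback codes in \cite{KY}.

Section \ref{sec:setup} sets up the problem and its link to set disjointness. Sections \ref{sec:ach} and \ref{sec:conv} give the achievability and converse bounds for $b\ge k$. Section \ref{sec:cr} treats conflict resolution, Section \ref{sec:multi} allows several users per slot, and Section \ref{sec:down} returns to the downlink. Bounds that follow from classic techniques are labeled propositions, and new results are labeled theorems.

Throughout, $[n]=\{1,\dots,n\}$, and $\binom{[n]}{k}$ is the collection of its $k$-element subsets, with $2\le k\le n$. We write $\log$ for the binary logarithm and $\ln$ for the natural one. Ranks are over the reals. The entrywise product of matrices is $P\circ Q$. It is a submatrix of the Kronecker product, so $\rank(P\circ Q)\le\rank(P)\rank(Q)$.

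\section{Uplink for Collision-Free Scheduling}\label{sec:setup}

\subsection{Problem Formulation}

An \emph{additive uplink with $q$ states} consists of a set $\Gamma$ of size $q$, an associative and commutative addition on $\Gamma$ with a zero, and an output map $\psi$ on $\Gamma$. Each active user sends an element of $\Gamma$, and the BS observes $\psi$ of the sum.

The main example is the \emph{$d$-counting channel}, for $d\ge2$. Here $\Gamma=\{0,\dots,d\}$, sums are truncated at $d$, $\psi$ is the identity, and each user sends $0$ or $1$. The case $d=2$ is the \emph{collision channel}, whose outputs $0,1,2$ mean idle, success and collision. The case $d=k$ is full multiplicity feedback. Addition modulo $q$ is another example.

A protocol of length $t$ runs as follows on an activity pattern $\bA\in\binom{[n]}{k}$. After each slot, all users are told the output. In slot $\tau$, given the history $y^{\tau-1}=(y_1,\dots,y_{\tau-1})$, active user $i$ sends $\phi_\tau(i,y^{\tau-1})$, and the output is
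\begin{equation}\label{eq:run}
y_\tau=\psi\Big(\sum_{i\in\bA}\phi_\tau(i,y^{\tau-1})\Big).
\end{equation}
Any message that the BS could send is a function of the history, so this model includes all forms of feedback. At the end, with $y=y^t$, active user $i$ takes the slot $g(i,y)\in[b]$. The protocol is \emph{collision-free} if, for every $\bA$, the users of $\bA$ take distinct slots. Let $t^*(n,k,b)$ be the least length of such a protocol. Protocols are deterministic and may depend on $n$ and $k$.

In \emph{conflict resolution} on the $d$-counting channel, the payloads are sent within the protocol itself. The users that would send $1$ in slot $\tau$ form the \emph{enabled set} $\bS_\tau\subseteq[n]$, which depends on the history. Every $i\in\bA$ must have a slot with $\bS_\tau\cap\bA=\{i\}$. Let $t^*_d(n,k)$ be the least length that guarantees this. For $d=2$, this is the problem with feedback $0,1,2+$ studied in \cite{GW}. The feedback reports that a success has occurred, but not who sent the packet. Section \ref{sec:header} lets packets carry control information as well.

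\subsection{Two-User Example}

Take $k=b=2$ on the collision channel. Imagine that the two active users are copies of the same user $i$. They always act together, so every output is $0$ or $2$, and at most $2^t$ histories arise as $i$ varies.

If $i\ne j$ produce the same history $y$, then they transmit in the same slots along $y$. The true pattern $\{i,j\}$ then also produces $y$, which forces $g(i,y)\neq g(j,y)$. At most two users can therefore share a history, so $t\ge\log(n)-1$. By contrast, a BS that knows the two users needs only about $\log\log(n)$ bits of feedback \cite{KY}.

For larger $k$, one can keep about $k/2$ such pairs and attribute each collision to one of them. Naming the responsible pair costs about $\log(k)$ bits per slot, which leads to a bound of the order found in \cite{GW}. The argument below never names the pair.

\subsection{Reformulation via Set Disjointness}

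Put $s=\lfloor k/2\rfloor$. The \emph{disjointness matrix} $D$ has rows $\bX\in\binom{[n]}{s}$ and columns $\bY\in\binom{[n]}{k-s}$. Its entry is $1$ if $\bX\cap\bY=\varnothing$, and $0$ otherwise.

\begin{prop}[Gottlieb \cite{Got}]\label{prop:rank}
If $s\le u\le n-s$, the inclusion matrix of the $s$-subsets against the $u$-subsets of $[n]$ has rank $\binom ns$. Taking complements of the columns, with $u=n-k+s$, gives $\rank(D)=\binom ns$.
\end{prop}

Define the \emph{run on $(\bX,\bY)$} by replacing the sum in \eqref{eq:run} with the sum over $\bX$ plus the sum over $\bY$. A user in both sets is counted twice. If the sets are disjoint, this is the true run on $\bX\cup\bY$. For a history $y$, let $H_y(\bX,\bY)$ be $1$ if the run on $(\bX,\bY)$ produces $y$, and $0$ otherwise.

For an output symbol $z$, let $M_z$ be the $q\times q$ zero-one matrix with $M_z(\alpha,\beta)=1$ exactly when $\psi(\alpha+\beta)=z$. Set
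\begin{equation}
\rho=\sum_z\rank(M_z).
\end{equation}
These matrices have $q^2$ nonzero entries in total, so $\rho\le q^2$. On the collision channel, $M_0,M_1,M_2$ have ranks $1,2,3$, so $\rho=6$.

\begin{lem}\label{lem:hist}
Every protocol of length $t$ satisfies $\sum_y\rank(H_y)\le\rho^t$.
\end{lem}
\begin{IEEEproof}
Fix $y$ and put $\sigma_\tau(\bX)=\sum_{i\in\bX}\phi_\tau(i,y^{\tau-1})$. Since $y$ is fixed, this depends on $\bX$ alone. By induction on the slots,
\begin{equation}
H_y(\bX,\bY)=\prod_{\tau=1}^t M_{y_\tau}\big(\sigma_\tau(\bX),\sigma_\tau(\bY)\big).
\end{equation}
The $\tau$th factor is obtained from $M_{y_\tau}$ by selecting and repeating rows and columns. Hence $\rank(H_y)\le\prod_\tau\rank(M_{y_\tau})$. Summing over $y$ gives the claim.
\end{IEEEproof}

\subsection{Relation to Earlier Work}

For non-adaptive conflict resolution, a tight converse is due to Clementi, Monti and Silvestri \cite{CMS}. It does not apply when the enabled sets depend on collision feedback. Randomized protocols need only $O(k)$ slots on average \cite{GFL}, so the worst-case deterministic requirement, which is also that of \cite{KY}, is essential here.

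The rank method is due to Mehlhorn and Schmidt \cite{MS}. That it gives an $\Omega(k\log(n/k))$ bound on the deterministic communication complexity of sparse disjointness is well known \cite{KN,HW}. What this paper adds is the reduction from scheduling through duplicated users, and the consequences drawn from it.

\section{Achievable Uplink Length}\label{sec:ach}

Both protocols in this section are variants of the tree algorithm \cite{Cap,TM}. We include their analysis so that the converses can be compared with explicit bounds.

\subsection{Scheduling}

We use the following coin-weighing fact \cite{GK}, whose short proof is recalled in Appendix \ref{app:coin}.

\begin{lem}\label{lem:coin}
For $d\ge2$ there are $O(d/\log(d))$ subsets of $[d]$ whose subset sums determine every vector of $d$ nonnegative integers with total at most $d$.
\end{lem}

\begin{prop}\label{prop:sched}
Let $k\le b\le n$. On the collision channel,
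\begin{equation}\label{eq:ach2}
t^*(n,k,b)\le k\big(\log(n/b)+4\big).
\end{equation}
On the $d$-counting channel with $2\le d\le k$,
\begin{equation}\label{eq:achd}
t^*(n,k,b)=O\Big(k+\frac{k\log(n/b)}{\log(d)}\Big).
\end{equation}
\end{prop}
\begin{IEEEproof}
Divide $[n]$ into $k$ cells of size at most $\lceil n/k\rceil$ and enable each once. In each later round, halve every cell that has two or more active users, and learn the truncated count of both halves.

Put $w=\lfloor b/k\rfloor$. Since $\lceil n/k\rceil/w\le4n/b$, after at most $\log(n/b)+3$ rounds every cell with two or more active users has size at most $w$. Give one slot to each member of such a cell, and one slot to each cell with a single active user. At most $k$ cells are occupied, so at most $kw\le b$ slots are used. A round halves at most $k/2$ cells and so takes at most $k$ uplink slots. This proves \eqref{eq:ach2}.

For \eqref{eq:achd}, at most $2k/d$ cells have $d/2$ or more active users, and we enable their halves one at a time. The other cells have known counts below $d/2$. Pack them greedily into at most $2k/d+1$ batches, each with total count below $d$. Within a batch no truncation occurs, so Lemma \ref{lem:coin} finds the counts of all left halves in $O(d/\log(d))$ slots. The right halves follow by subtraction. A round now takes $O(k/\log(d))$ slots.
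\end{IEEEproof}

\subsection{Conflict Resolution}

Call a protocol \emph{quiet} if a user never transmits after its success. The next protocol uses two familiar devices \cite{Gal}: it skips slots that are certain to collide, and it returns unexplored halves to the pool.

\begin{prop}\label{prop:cr}
There is a quiet conflict resolution protocol on the collision channel of length at most
\begin{equation}\label{eq:achcr}
\lfloor k/2\rfloor\big(\lceil\log(n/k)\rceil+1\big)+2k.
\end{equation}
\end{prop}
\begin{IEEEproof}
Let $L=\lceil\log(n/k)\rceil$. Divide $[n]$ into $k$ cells of size at most $2^L$ and handle them in turn. Enable the unserved users of the current cell. An idle slot or a success finishes the cell. A collision starts a descent, after which the cell is enabled again.

A descent keeps a set known to contain at least two unserved active users, and enables its left half. After a collision it moves to the left half. After an idle slot it moves to the right half. After a success it enables the right half, which cannot be idle. It then stops if this is a success, and moves to the right half otherwise.

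Every descent stops within $L$ steps and serves at least two users, so there are at most $\lfloor k/2\rfloor$ descents. Each uses one starting slot and at most $L$ slots for left halves. At most $k$ slots in total are used for right halves, since each follows a success. Another $k$ slots finish the cells.
\end{IEEEproof}

\section{Converse for Minimum Uplink Length for $b\ge k$}\label{sec:conv}

\begin{thm}\label{thm:main}
Let $k\le b\le n$ and $s=\lfloor k/2\rfloor$. On any additive uplink with $q\ge2$ states, a collision-free protocol of length $t$ satisfies
\begin{equation}\label{eq:main}
\rho^{\,t}\ \ge\ \binom ns\Big/\binom bs\ \ge\ (n/b)^s.
\end{equation}
In particular,
\begin{equation}
t^*(n,k,b)\ \ge\ \frac{\lfloor k/2\rfloor\log(n/b)}{2\log(q)}.
\end{equation}
Thus $t^*(n,k,b)=\Theta(k\log(n/b))$ on the collision channel for $n\ge2b$. On the $d$-counting channel with $2\le d\le k$ and $n\ge db$, it is $\Theta(k\log(n/b)/\log(d))$.
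\end{thm}
\begin{IEEEproof}
For a history $y$, list the slots $g(i,y)$ for $i\in\bX$ and then for $i\in\bY$. Let $G_y(\bX,\bY)$ be $1$ if these $k$ slots are all distinct, and $0$ otherwise. We claim that
\begin{equation}\label{eq:decomp}
D=\sum_yH_y\circ G_y .
\end{equation}
Each pair $(\bX,\bY)$ has exactly one history $y$ with $H_y(\bX,\bY)=1$. If the sets are disjoint, then $y$ is the history of the true pattern $\bX\cup\bY$, and $G_y(\bX,\bY)=1$ because the protocol is collision-free. If they share a user $i$, then $g(i,y)$ is listed twice, and $G_y(\bX,\bY)=0$. This proves \eqref{eq:decomp}.

A nonzero row of $G_y$ is determined by the set of $s$ slots taken by $\bX$, so $\rank(G_y)\le\binom bs$. Proposition \ref{prop:rank} and Lemma \ref{lem:hist} now give
\begin{equation}
\binom ns\le\sum_y\rank(H_y)\rank(G_y)\le\rho^t\binom bs .
\end{equation}
The second inequality in \eqref{eq:main} holds because $(n-l)/(b-l)\ge n/b$ for $0\le l<s$. The remaining statements follow from $\rho\le q^2$ and Proposition \ref{prop:sched}.
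\end{IEEEproof}

Extra slots thus help the two links very differently. Taking $b=2k$ removes about one of the $1.44$ feedback bits per user \cite{KY}. The uplink cost keeps its order unless $\log(n/b)$ is much smaller than $\log(n/k)$. For $n=10^6$ and $k=b=1000$, the first inequality in \eqref{eq:main} shows that more than $2000$ slots of the collision channel must precede the $1000$ payload slots.

\section{Converse for Conflict Resolution}\label{sec:cr}

\subsection{Optimality of the Tree Algorithm}

\begin{thm}\label{thm:cr}
For all $2\le k\le n$,
\begin{equation}\label{eq:cr}
t^*_2(n,k)\ \ge\ \frac{\log\binom{n}{\lfloor k/2\rfloor}}{\log(6)}\ \ge\ \frac{\lfloor k/2\rfloor\log(2n/k)}{\log(6)}.
\end{equation}
Thus $t_2^*(n,k)=\Theta(k+k\log(n/k))$. More generally, for $2\le d\le k$,
\begin{equation}\label{eq:crd}
t^*_d(n,k)=\Theta\Big(k+\frac{k\log(n/k)}{\log(d)}\Big).
\end{equation}
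\end{thm}
\begin{IEEEproof}
Take a protocol of length $t$ on the $d$-counting channel. Let $V_y(\bX,\bY)$ be $1$ if every user of $\bX$ is enabled in some slot $\tau$ with $y_\tau=1$, and $0$ otherwise. This does not depend on $\bY$, so $\rank(V_y)\le1$.

Let $y$ be the history of the run on $(\bX,\bY)$. If the sets are disjoint, every user of $\bX$ is served, so $V_y(\bX,\bY)=1$. If $i\in\bX\cap\bY$, every slot that enables $i$ has output at least $2$, so $V_y(\bX,\bY)=0$. Hence $D=\sum_yH_y\circ V_y$, and
\begin{equation}
\binom ns\le\rho^t .
\end{equation}
For $d=2$ we have $\rho=6$, and $\binom ns\ge(2n/k)^s$ gives \eqref{eq:cr}. In general $\rho\le(d+1)^2$. Together with the trivial bound $t\ge k$, this gives the lower bound in \eqref{eq:crd}. For the upper bound, run the protocol of Proposition \ref{prop:sched} with $b=k$, and then the $k$ scheduled slots.
\end{IEEEproof}

On the collision channel, no deterministic protocol therefore has worst-case throughput better than $O(1/\log(2n/k))$. Full adaptivity gains only a constant factor over the non-adaptive protocol of \cite{KG}.

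\subsection{Partial Service and Control Headers}\label{sec:header}

Two relaxations might seem to avoid this cost. One may serve only some of the users, as in approximate perfect hashing \cite{ST}. One may also let each successful packet carry a \emph{header} of $B$ bits. The header is any function of the sender's index and the history, and it becomes part of the history seen by all. The next result treats both relaxations, and it also sharpens the constant.

\begin{thm}\label{thm:header}
Let $k$ be even and $1\le j\le k$. Suppose that a quiet protocol on the collision channel, with $B$-bit headers, serves at least $j$ users of every activity pattern within $t$ slots. If $\Lambda=\log(n/k)-2B\ge1$, then
\begin{equation}\label{eq:header}
t\ \ge\ \frac j4\big(\Lambda-2\log(\Lambda)\big).
\end{equation}
\end{thm}
\begin{IEEEproof}
We first normalize the protocol. After a success in slot $\tau$, remove all of $\bS_\tau$ from every later enabled set. Its only active member has been served, so no true run changes. After the $j$th success, enable no one. Every true run now has exactly $j$ successes, and their enabled sets are pairwise disjoint.

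Run the protocol on $(\bX,\bY)$, where both sets have size $s=k/2$. In each slot, let $\alpha$ and $\beta$ be the numbers of enabled users in $\bX$ and in $\bY$. Record which of the following cases occurs:
\begin{itemize}
\item idle: $\alpha=\beta=0$;
\item collision: $\alpha\ge2$; or $\alpha=1$, $\beta\ge1$; or $\alpha=0$, $\beta\ge2$;
\item success: $(\alpha,\beta)=(1,0)$ or $(0,1)$, along with the header.
\end{itemize}
A record fixes the history, and each case is a condition on $\bX$ together with a condition on $\bY$. The pairs with a given record therefore form a rectangle, that is, a set of rows times a set of columns. These rectangles partition $D$. Every nonzero entry of $D$ lies in a rectangle with exactly $j$ successes, and the number of such rectangles is at most
\begin{equation}\label{eq:count}
\binom tj\,2^{(B+1)j}\,4^{t-j}.
\end{equation}

Fix one of them. By symmetry, suppose that $j'\ge\lceil j/2\rceil$ of its successes come from $\bX$. Let $\bU$ be the union of the enabled sets of these slots. Throughout the rectangle, $|\bX\cap\bU|=j'$ and $\bY\cap\bU=\varnothing$. Hence $D(\bX,\bY)$ depends on $\bX$ only through $\bX\setminus\bU$, a set of size $s-j'$. Since $s\le n/2$, the restriction of $D$ to the rectangle has rank at most $\binom n{s-\lceil j/2\rceil}$.

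By Proposition \ref{prop:rank}, the quantity \eqref{eq:count} is thus at least
\begin{equation}
\binom ns\Big/\binom n{s-\lceil j/2\rceil}\ \ge\ \Big(\frac{n-s}{s}\Big)^{\lceil j/2\rceil}\ \ge\ \Big(\frac nk\Big)^{j/2}.
\end{equation}
Put $u=t/j$ and use $\binom tj\le(eu)^j$. Taking logarithms gives
\begin{equation}
u+\tfrac12\log(eu/2)\ge\Lambda/4 .
\end{equation}
If $u\ge\Lambda/4$, then \eqref{eq:header} is immediate. Otherwise $eu/2<\Lambda$, and \eqref{eq:header} follows from the last display.
\end{IEEEproof}

With $j=k$ and $B=0$, Theorem \ref{thm:header} and Proposition \ref{prop:cr} place the optimal length of a quiet protocol between
\begin{equation}
\big(\tfrac14-o(1)\big)k\log(n/k)\quad\text{and}\quad\big(\tfrac12+o(1)\big)k\log(n/k)
\end{equation}
as $n/k\to\infty$, uniformly over even $k$. The order is the same for $j=\Omega(k)$ and $B\le0.49\log(n/k)$.

An uplink overhead of $\Omega(\log(n/k))$ per served user is therefore paid either in slots or in header bits. For $B\ge\frac12\log(n/k)$, and in particular when each success announces the sender's full index, we make no claim about the number of slots.

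\section{Uplink Length for $b<k$}\label{sec:multi}

Following \cite{KY}, suppose now that each scheduled slot can hold up to $m$ users, where $m<k\le mb$. A duplicated user no longer causes a violation, so the rank argument does not apply. We use $m+1$ copies instead. The proof, in Appendix \ref{app:multi}, adapts the thickness method of Raz and McKenzie \cite{RM}, which Loff and Mukhopadhyay \cite{LM} applied to two-party equality tests.

\begin{thm}\label{thm:multi}
Let $r=m+1$, $K=\lfloor k/r\rfloor$, $N=\lfloor(n-m)/K\rfloor$, and
\begin{equation}
\delta=\big\lfloor\max\{mb,\,k\ln(n)\}\big\rfloor+1,\qquad\Delta=2q^rK\delta .
\end{equation}
If $N\ge\Delta$, then on any additive uplink with $q$ states, every protocol that always schedules at most $m$ users per slot has length
\begin{equation}
t\ \ge\ \frac{K\log(N/\Delta)}{r\log(q)+1}.
\end{equation}
\end{thm}

Fix $m$, $q$ and $\epsilon>0$, and let $b\le k$. Then $N/\Delta=\Omega(n/(k^3\log(n)))$, so $t=\Omega(k\log(n))$ for all large $n\ge k^{3+\epsilon}$. On the collision channel this is tight, because the slots of a schedule from Proposition \ref{prop:sched} can be merged in groups of $m$. We have not determined the best dependence on $m$.

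\section{A Consequence for Fixed-Length Feedback Codes}\label{sec:down}

We finally return to the downlink, with $b=k$. A fixed-length feedback code is a perfect hash family \cite{KY}. This is a list of maps $h_1,\dots,h_T:[n]\to[k]$ such that every activity pattern is mapped bijectively by at least one of them. Put $p=k!/k^k$.

Random coding gives $T=O(k\log(n)/p)$. The converse of Fredman and Koml\'os \cite{FK} is $T\ge(1-o(1))\log(n)/(kp)$ for fixed $k$. Both bounds have been strictly improved \cite{GR,LS}, but a gap of order $k^2$ remains.

Let $\mu(\bA)$ be the number of maps that are bijective on $\bA$. For $C\ge1$, call the family \emph{$C$-flat} if $\mu(\bA)\le CpT$ for all $\bA$. Two standard classes are flat.

First, a random family with $T=\lceil k\ln(n)/p\rceil$ is perfect and $4$-flat with positive probability. Indeed, $\mu(\bA)$ is binomial with mean $pT\ge k\ln(n)$. Each of the events $\mu(\bA)=0$ and $\mu(\bA)>4pT$ has probability below $n^{-k}$, and there are at most $n^k/2$ patterns.

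Second, consider the balanced families of Alon and Gutner \cite{AG}, in which $\max\mu\le c\min\mu$ for a constant $c$. A single map is bijective on at most $(n/k)^k$ patterns, so the average of $\mu$ is at most $2pT$ when $n\ge k^2$. These families are then $2c$-flat.

\begin{thm}\label{thm:flat}
Every $C$-flat perfect hash family satisfies
\begin{equation}
T\ \ge\ \frac{\log(2n/k)}{9\,C\,p}.
\end{equation}
Thus for fixed $C$, the converse for flat families is stronger than the Fredman--Koml\'os bound by a factor of order $k$.
\end{thm}
\begin{IEEEproof}
Every family is $(1/p)$-flat, so we may assume $Cp\le1$. Let $E_l(\bX,\bY)$ be $1$ if the values of $h_l$ on $\bX$ and on $\bY$, listed together, are all distinct, and $0$ otherwise. As in Theorem \ref{thm:main}, $\rank(E_l)\le\binom ks\le2^k$.

On intersecting pairs, every $E_l$ vanishes. On a disjoint pair, the number of $l$ with $E_l=1$ is between $1$ and $W=CpT$. By inclusion and exclusion,
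\begin{equation}
D=\sum_{i=1}^{\lfloor W\rfloor}(-1)^{i+1}\sum_{l_1<\dots<l_i}E_{l_1}\circ\dots\circ E_{l_i}.
\end{equation}
Taking ranks, and using $W\le T$,
\begin{equation}
\binom ns\le\sum_{i\le W}\binom Ti2^{ki}\le\sum_{i\le W}\binom{2^kT}{i}\le\Big(\frac{e2^kT}{W}\Big)^{W}.
\end{equation}
Since $T/W\le1/p\le e^k$, it follows that
\begin{equation}
s\log(2n/k)\le CpT\big(k\log(2e)+\log(e)\big).
\end{equation}
Finally, $k\log(2e)+\log(e)\le9\lfloor k/2\rfloor$ for all $k\ge2$.
\end{IEEEproof}

Rank arguments have been used before for families with $\mu$ exactly constant \cite{AG2,Pratt}. Expansions of this kind for covers of bounded multiplicity appear in \cite{KNSW,Alon}. Theorem \ref{thm:flat} does not improve the converse for unrestricted families. It does show that a sequence of families with $T=o(\log(2n/k)/p)$ must cover some patterns far more often than the average.

\section{Conclusions}

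This paper studies the uplink cost of deterministic collision-free scheduling. Although a schedule can be announced with a constant number of bits per user, finding one takes order $\log(n/b)$ bits of uplink per user, however much feedback is available. On the collision channel this settles the worst-case length of conflict resolution at $\Theta(k+k\log(n/k))$, and it gives the order for every level of multiplicity feedback. The detection phase of scheduled random access is therefore optimal in order among zero-error deterministic schemes.

The paper does not determine the exact leading constant for quiet protocols, which lies between $1/4$ and $1/2$. It also leaves open the dependence on $m$ in Theorem \ref{thm:multi}, and whether the flatness assumption can be removed from Theorem \ref{thm:flat}.

\appendices

\section{Proof of Lemma \ref{lem:coin}}\label{app:coin}

Let $v\ne0$ be the difference of two admissible vectors, and suppose that it has $w$ nonzero entries. By the Littlewood--Offord bound of Erd\H{o}s \cite{Erd}, its sum over a uniformly random subset of $[d]$ vanishes with probability at most
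\begin{equation}
2^{-w}\binom w{\lfloor w/2\rfloor}\le\min\{1/2,\,w^{-1/2}\}.
\end{equation}
There are at most $\binom{2d}d^2\le16^d$ such differences. At most $(3d^2)^{\sqrt d}$ of them have $w\le\sqrt d$, since their entries lie in $[-d,d]$.

With $u$ independent random subsets, the expected number of differences whose sums all vanish is at most
\begin{equation}
16^d\,d^{-u/4}+(3d^2)^{\sqrt d}\,2^{-u}.
\end{equation}
This is below $1$ for some $u=O(d/\log(d))$.\hfill$\blacksquare$

\section{Proof of Theorem \ref{thm:multi}}\label{app:multi}

Choose disjoint cells $\bC_1,\dots,\bC_K\subseteq[n]$ of size $N$, and a set $\bE$ of $k-rK\le m$ further users. The users of $\bE$ are always active. We construct a history one slot at a time.

\emph{The state.} After $\tau$ slots, we hold a history $y^\tau$, a set $\bJ\subseteq[K]$ of \emph{open} cells, and a nonempty set $\cF\subseteq\prod_{j\in\bJ}\bC_j$. For $j\in\bJ$, let $\pi_j$ delete coordinate $j$. A \emph{$j$-fiber} is a class of points of $\cF$ with the same image under $\pi_j$.

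Each closed cell has a coloring with colors $[r]$. For each $x\in\cF$ and $\ell\in[r]$, we hold a set $\bZ_\ell(x)$ with one user from each cell. The following conditions are maintained.
\begin{enumerate}
\item In each open cell $j$, the user of $\bZ_\ell(x)$ is $x_j$. In each closed cell, it has color $\ell$.
\item For each $\sigma\le\tau$ and each $\ell$, the sum
\[
a_{\sigma,\ell}=\sum_{i\in\bZ_\ell(x)}\phi_\sigma(i,y^{\sigma-1})
\]
does not depend on $x$. Moreover,
\[
y_\sigma=\psi\Big(\sum_{\ell}a_{\sigma,\ell}+\sum_{i\in\bE}\phi_\sigma(i,y^{\sigma-1})\Big).
\]
\item Every fiber has at least $\delta$ points.
\end{enumerate}
Initially all cells are open and $\cF$ is the full product. Note that $r\le\delta\le\Delta\le N$.

\emph{Closing a cell $j$.} Color $\bC_j$ uniformly at random. By condition 3, the probability that some $j$-fiber misses some color in coordinate $j$ is at most
\begin{equation}
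N^{K-1}re^{-\delta/r}\le N^Ke^{-\delta/r}<1,
\end{equation}
because $\delta>rK\ln(N)$. Fix a coloring for which every $j$-fiber has all $r$ colors.

Replace $\cF$ by $\pi_j\cF$. For each point $x'$ of this set and each $\ell$, choose a point $x$ above $x'$ whose $j$th coordinate has color $\ell$, and put $\bZ_\ell(x')=\bZ_\ell(x)$. Conditions 1 and 2 persist. So does condition 3, since a fiber in another direction projects injectively into a fiber of $\pi_j\cF$.

\emph{Advancing one slot.} Suppose that
\begin{equation}\label{eq:avg}
|\cF|\ge\Delta|\pi_j\cF|\quad\text{for all }j\in\bJ,
\end{equation}
as is true initially. Classify the points $x$ by the $r$ sums $\sum_{i\in\bZ_\ell(x)}\phi_{\tau+1}(i,y^\tau)$. Keep a largest class, which has at least $|\cF|/q^r$ points, and define $y_{\tau+1}$ by condition 2.

Now repeatedly delete any fiber with fewer than $\delta$ remaining points. By \eqref{eq:avg}, there are at most $K|\cF|/\Delta$ fibers in all, and each is deleted at most once. Hence at most $\delta K|\cF|/\Delta=|\cF|/(2q^r)$ points are lost. At least $|\cF|/(2q^r)$ points remain, and condition 3 holds. Finally, close cells that violate \eqref{eq:avg}, one at a time, until none does.

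\emph{All cells close within $t$ slots.} Suppose instead that some cell $j$ is still open after slot $t$. Close all the other open cells. Then $\cF$ is a subset of $\bC_j$ with at least $\delta>mb$ elements. So $r$ distinct users $x_1,\dots,x_r\in\cF$ have the same slot $g(\cdot,y^t)$.

By condition 1, the sets $\bZ_1(x_1),\dots,\bZ_r(x_r)$ are pairwise disjoint. Together with $\bE$, they form an activity pattern of size $k$. By condition 2 and induction on the slots, this pattern produces the history $y^t$. It therefore places $m+1$ users in one slot, which is a contradiction.

\emph{Counting.} The potential $\Phi=|\bJ|\log(N)-\log|\cF|$ starts at zero and is never negative. Each slot raises it by at most $\log(2q^r)$. Closing a cell that violates \eqref{eq:avg} lowers it by at least $\log(N/\Delta)$. All $K$ cells are closed in this way within $t$ slots, so
\begin{equation}
t\log(2q^r)\ge K\log(N/\Delta),
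\end{equation}
which is the claimed bound.\hfill$\blacksquare$

\end{document}
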